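\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\intt}{\operatorname{int}}

\title{Complex chains of chords: no convex body has two equisectional points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An interior point of a convex body $K\subset\R^n$ is $k$-equisectional if all
$k$-dimensional sections of $K$ through it have the same volume. The equichordal
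problem, solved by Rychlik, asks whether there can be two such points when $k=1$.
We show that there cannot be two for any $n$ and any $2\le k\le n-1$.
\end{abstract}

\section{Introduction}
A set $K\subset\R^n$ is \emph{star-shaped about $o$} if
$K=\{o+ru:u\in S^{n-1},\ 0\le r\le\rho_o(u)\}$ for a positive continuous function
$\rho_o$. A convex body is star-shaped about each of its interior points. We call
such a point $o$ \emph{$k$-equisectional} if all $k$-dimensional planes through $o$
cut $K$ in sets of equal volume, and \emph{$p$-equichordal} if
\[
 \rho_o(u)^p+\rho_o(-u)^p
\]
does not depend on $u$. Many bodies have one point of either kind.

Fujiwara \cite{Fu} and Blaschke, Rothe and Weitzenb\"ock \cite{BRW} asked whether a
planar body can have two $1$-equichordal points. Wirsing \cite{Wi} proved that its
boundary would be analytic, and Sch\"afke and Volkmer \cite{SV} ruled out small
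eccentricities. Rychlik \cite{Ry} proved that no such body exists.

The answer depends on the exponent: the foci of an ellipse are $(-1)$-equichordal
(see \cite{Fa}). General exponents belong to Gardner's theory of chord functions;
see \cite{Ga87} and \cite[Section 6.3]{Ga}. Local uniqueness results for such
problems are given in \cite{PM}. The positive integer exponents correspond to the
higher-dimensional form of the equichordal problem.

\begin{question}
Can a convex body in $\R^n$ have two $k$-equisectional points, where $2\le k\le n-1$?
\end{question}

We know of no earlier answer for any $k\ge2$. We prove the following.

\begin{theorem}\label{thm-sections}
Let $n\ge3$ and $2\le k\le n-1$. No set $K\subset\R^n$, convex or not, has two
$k$-equisectional points.
\end{theorem}

\begin{theorem}\label{thm-chords}
Let $1<p\le4$ or $p\ge5$. No planar set has two $p$-equichordal points.
\end{theorem}

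The proof does not cover the non-integer exponents $4<p<5$, which are not needed for
Theorem \ref{thm-sections}.

Our scheme resembles Segal's answer to Milman's question on polarity \cite{Se}. There,
an identity between bodies becomes a rule sending one boundary point to the next.
Along an orbit a defect flips its sign while an auxiliary function is monotone, and
in the counterexample the orbits accumulate at the two ends of an axis. Here the
orbits are the classical chains of chords. The sign flip (Lemma \ref{lem:flip}) forces
them onto one analytic curve. As in \cite{Ry}, we continue this curve to the complex
domain. The new step is to show, by counting intersections of the curve with its
mirror image, that it misses the symmetric position a body would require. For $p\le4$
we control the curve on a whole half-plane. For $p\ge5$ we use a quantity that is
controlled along complex orbits (Lemma \ref{lem:barrier}).

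\section{Chains of chords}
Powers and logarithms are principal. For $p>1$ we write
\[
 h=\frac{\pi}{2p},\qquad \varrho=2^{-1/p},\qquad z^*=(1-z^p)^{1/p},\qquad
 \cS=\{z:|\arg z|<h,\ \Re z^p\ge\tfrac12\}.
\]
The set $\cS$ is closed, and $z^*=\bar z$ on $\partial\cS$.

Assume that $L\subset\R^2$ has $p$-equichordal points $o_1\ne o_2$ on the $x$-axis,
with constants $c_1,c_2$. Polar coordinates about $o_j$ give
\[
 \int_L|y|^{p-2}\,dx\,dy=\frac{c_j}{p}\int_0^\pi\sin^{p-2}\theta\,d\theta .
\]
So $c_1=c_2$, and we rescale to make both equal to $1$. Put $\eps=|o_1-o_2|<1$. Since
$(x+\eps)^p-x^p$ is strictly increasing, the two ends of the axial chord have the same
distance $b_\infty$ from the nearer of $o_1,o_2$. With $a_\infty=b_\infty+\eps$ we
have $a_\infty^p+b_\infty^p=1$.

Take $P_0\in\partial L$ off the axis, and draw chords $P_0P_1,P_1P_2,\dots$ through
$o_1,o_2,o_1,\dots$ in turn. Let $a_k$ be the distance from $P_k$ to the centre used
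next, and $b_k$ its distance to the other centre. Let $C_k$ be the cosine of the
exterior angle of the triangle $o_1o_2P_k$ at the latter centre. Then
\begin{equation}\label{eq:chain}
 a_k=b_{k+1}^*,\qquad a_k^2=b_k^2+2\eps b_kC_k+\eps^2,\qquad a_kC_{k+1}=b_kC_k+\eps .
\end{equation}
Any complex solution of \eqref{eq:chain} is called a \emph{chain}, and those just
constructed are \emph{geometric}. With $q_k=(1-C_k)/(1+C_k)$, every chain satisfies
\begin{gather}
 2\eps C_k=\frac{a_k^2-b_k^2-\eps^2}{b_k},\qquad
 2\eps C_{k+1}=\frac{a_k^2-b_k^2+\eps^2}{a_k},\label{eq:C}\\
 q_{k+1}=q_k\Bigl(\frac{a_k+b_k-\eps}{a_k+b_k+\eps}\Bigr)^2,\qquad
 b_k^2(1-C_k^2)=a_k^2(1-C_{k+1}^2).\label{eq:q}
\end{gather}
The step $(b_k,C_k)\mapsto(b_{k+1},C_{k+1})$ is holomorphic near its fixed point
$(b_\infty,1)$.

\begin{lemma}\label{lem:flip}
Let $b=F(C)$ be a holomorphic graph through $(b_\infty,1)$ that is invariant under the
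step. Then every geometric chain satisfies $b_k=F(C_k)$ for all large $k$.
\end{lemma}
\begin{proof}
Since $L$ is bounded, \eqref{eq:q} gives $C_k\to1$, and hence $b_k\to b_\infty$. The
step preserves the line $C=1$, on which its derivative at the fixed point is
$-(a_\infty/b_\infty)^{p-1}$. So the defect $d_k=b_k-F(C_k)$ satisfies
\[
 d_{k+1}=-\bigl((a_\infty/b_\infty)^{p-1}+o(1)\bigr)d_k .
\]
A nonzero defect therefore flips its sign and grows at each step, whereas $d_k\to0$.
\end{proof}

\section{Exponents up to four}
We construct the invariant graph as a function of the cotangent $s=C/\sqrt{1-C^2}$.
Let $H=\{\Re s>0\}$, $I=[-i,i]$, and $\omega(s)=\sqrt{1+s^2}$ on $\overline H$. For a
geometric chain,
\begin{equation}\label{eq:s}
 s_{k+1}-s_k=\frac{\eps\sqrt{1+s_k^2}}{b_k}=\frac{\eps\sqrt{1+s_{k+1}^2}}{a_k}.
\end{equation}

\subsection{A fixed point problem}
Let $1<p<4$. Let $\cA$ be the set of functions $F$ that are continuous on
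$\overline H\cup\{\infty\}$, holomorphic in $H$, real on $i\R\setminus I$, and satisfy
$\Re F\ge0$ and $F(\bar s)=\overline{F(s)}$. We give this closed convex set the uniform
norm. By reflection, each $F\in\cA$ extends to an even holomorphic function on
$\widehat\C\setminus I$. Hence $F(\infty)=\int_{-1}^1F(iv)\,d\sigma(v)$, where
$d\sigma=dv/(\pi\sqrt{1-v^2})$. Values on $I$ are always limits from $H$.

Let $U$ be the relatively open set of $F\in\cA$ that take no value in $\cS$. A function
$F\in\overline U$ avoids $\intt\cS$, so $F^p$ avoids $[1,\infty)$. Thus $G=F^*\in\cA$
has no zeros, $\varrho\le G(\infty)\le1$, and $|\arg G|\le\gamma<\pi/2$. Here
$\gamma=h$ for $p\le3$, and $\gamma=\pi/3$ for $p>3$.

For $0<\kappa<1$ put $D=\kappa G(\infty)\,\omega/G$. This function extends to an odd
function on $\C\setminus I$, and Cauchy's formula gives
\[
 D(z)=\kappa z+\int_{-1}^1\frac{d\mu(v)}{z-iv},\qquad
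 d\mu=\kappa G(\infty)(1-v^2)\Re\frac1{G(iv)}\,d\sigma .
\]
The mass of $\mu$ is at most $1$. Define
\[
 \phi(z)=z-D(z),\qquad N(z)=\kappa+\int\frac{d\mu(v)}{|z-iv|^2},\qquad
 Z=\{z\in\overline H\setminus I:N(z)\le1\}.
\]
Then $\Re D(z)=N(z)\Re z$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
 |D(z)-D(z')|\le\sqrt{N(z)N(z')}\,|z-z'| .
\end{equation}
The inversion in the next lemma is modelled on Biane's argument \cite{Bi}.

\begin{lemma}\label{lem:inverse}
Let $\kappa\ge\kappa_0>0$. The distance from $Z$ to $I$ and the mass of $\mu$ on
$[-\frac12,0]$ and on $[0,\frac12]$ have positive lower bounds depending only on
$\kappa_0$ and $\gamma$. The map $\phi:Z\to\overline H$ is a homeomorphism. Its inverse
$g$ is holomorphic in $H$ and continues across every point $iu$ with $g(iu)\in H$.
\end{lemma}
\begin{proof}
Fix $\nu>1$ with $\nu\gamma<\pi/2$. The mean value formula for $G^\nu$ bounds
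$\int|G|^\nu d\sigma$, and hence $\int(\Re\frac1G)^{-\nu}d\sigma$. Let $E$ be an
interval of length $d$ in $[-1+d,1-d]$, and let $v_0\in E$. H\"older's inequality gives
\[
 \mu(E)\ge c\,(1-v_0^2)\,\sigma(E)^{1+1/\nu}\ge c'\,d^{\,3/2+1/(2\nu)} .
\]
So $N(z)\ge c''d^{-1/2+1/(2\nu)}$ at small distance $d$ from $I$. This proves the lower
bounds.

If $z\ne z'$ in $Z$ had the same image, equality would hold in \eqref{eq:CS}. Then
$(z-iv)/\overline{(z'-iv)}$ would be constant on the support of $\mu$. This forces
$z'=-\bar z$, and so $z=z'$. Thus $\phi$ is injective on $Z$. It is also proper, and
$\Re\phi=(1-N)\Re z$. Hence it maps $\{z\in H:N<1\}$ onto a nonempty open and closed
subset of $H$, that is, onto $H$. Finally $|D'|<N\le1$ on $Z\cap H$, so $\phi'\ne0$
there.
\end{proof}

For $t>1$ write $\phi(it)=i\chi(t)$. Then $\chi(t)=(1-\kappa)t+\int d\mu(v)/(t-v)$ is
positive and convex, $\chi(t)<t$, $\chi(1+)=1$, and $\chi'(t)=1-N(it)$. So $\chi$ has
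its minimum $u_*\in(0,1)$ at a point $t_*>1$. It follows that $g(iu)\in H$ for
$|u|<u_*$, and that $g$ maps $i[u_*,\infty)$ onto $i[t_*,\infty)$. Put
\[
 (T_\kappa F)(s)=\frac{\kappa G(\infty)\,\omega(s)}{g(s)-s}
 =G(g(s))\,\frac{\omega(s)}{\omega(g(s))},\qquad T_1F=0 .
\]
The first formula shows that $T_\kappa F\in\cA$, and that $\Re T_\kappa F(iu)=0$ for
$u_*\le|u|\le1$. Also $T_\kappa F(\infty)=(1-\kappa)G(\infty)$.

\begin{lemma}\label{lem:compact}
The map $T:\overline U\times[\kappa_0,1]\to\cA$ is continuous and has relatively compact
range.
\end{lemma}
\begin{proof}
Consider a sequence $(F_n,\kappa_n)$ with $\kappa_n\to\kappa$. By Harnack's inequality
we may assume that $G_n$ converges locally uniformly on $\widehat\C\setminus I$ and that
$\mu_n$ converges weakly. The sets $Z_n$ stay away from $I$.

If $\kappa<1$, the injectivity argument above applies to the limit. So $g_n$ converges
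uniformly in the spherical metric. Since $\phi_n(z)=(1-\kappa_n)z+O(1)$ on $Z_n$, the
second formula shows that $T_{\kappa_n}F_n$ converges uniformly. If $F_n\to F$, the
limit is $T_\kappa F$.

If $\kappa=1$, then $\mu_n([-1,1])\le(1-\kappa_n)(1+|z|)^2$ on $Z_n$, so $g_n\to\infty$
uniformly. As $|s|\le(1-\kappa_n)|g_n(s)|+O(1)$, we get $T_{\kappa_n}F_n\to0$.
\end{proof}

\begin{lemma}\label{lem:touch}
If $F\in\overline U$ and $T_\kappa F=F$, then $F\in U$.
\end{lemma}
\begin{proof}
We may assume $\kappa<1$. Suppose that $F$ takes a value in $\partial\cS$. By the open
mapping theorem this happens at points $iu\in I$, which we call \emph{contact points}.
They have $|u|<u_*$, so $F$ and $D$ continue holomorphically across them.

We first record a fact about $|u|<1$:
\begin{equation}\label{eq:ratio}
 \text{if }\ \overline{G(iu)}/F(iu)>0,\ \text{ then it is}\ge1,\text{ with equality
 only at contact points.}
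\end{equation}
Indeed, $F^p$ and $1-F^p$ then have opposite arguments, so $|\arg F|<h$. Hence
$\Re F^p\le\frac12$, which means $|F|\le|G|$.

The set $W=H\setminus Z$ is a Jordan domain, bounded by the segment $[-it_*,it_*]$ and
the arc $g([-iu_*,iu_*])$. On $W$ we have $-\phi(z)\in H$. Define
\[
 \Xi(z)=\log D(z)-\log D(-\phi(z)).
\]
There is $x>0$ with $D(x)=2x$. This point lies in $W$, and $\Xi(x)=0$. We show, on the
contrary, that $\Xi$ has no zero in $W$.

\smallskip\noindent\emph{The arc.} Here $\Xi(g(iu))=\log(\overline{G(iu)}/F(iu))$. By
\eqref{eq:ratio}, this avoids $(-\infty,0)$ and vanishes only at contact points. Near a
contact point it equals $\frac1p\log(1+\Theta/F^p)$, where $\Theta=1-2\Re F^p\ge0$. So
the zero has order at least two, and $\Re\Xi\ge0$ on the arc near it.

\smallskip\noindent\emph{The ends of the segment.} For $1<t\le t_*$ we have
$\arg D(it)=\pi/2$ and $|\arg D(-i\chi(t))|\le\gamma$. So $\Im\Xi(it)>0$, and likewise
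$\Im\Xi(-it)<0$. As $z\to\pm i$, $|D(z)|\asymp|z\mp i|^{1/2}$ and
$|D(-\phi(z))|\asymp|z\mp i|^{1/4}$. Thus $\Re\Xi\to-\infty$, while $\Im\Xi$ is bounded.

\smallskip\noindent\emph{The middle of the segment.} Let $z=iu$, $|u|<1$. Put $m=D(z)$
and $m_1=D(g(-z))=g(-z)+z$, so that $m_1/m=G(z)/\overline{F(z)}$. For $0<r\le1$ let
\[
 \Xi_r(z)=\log(rm)-\log D(rm-z).
\]
Then $\Xi_1=\Xi$, and $\Re\Xi_r\to-\infty$ as $r\to0$. Suppose $\Xi_r(z)\ge0$, that is,
$D(rm-z)=krm$ with $0<k\le1$. Then $N(rm-z)=k$, and \eqref{eq:CS} gives
$|krm-m_1|^2\le k|rm-m_1|^2$.

If $k<1$, this yields $|m_1|^2\le kr^2|m|^2$, so $|F(z)|>|G(z)|$. If $k=1$, then
$rm-z\in Z$ and $\phi(rm-z)=-z$, so $rm=m_1$. By \eqref{eq:ratio}, $r=1$ and $z$ is a
contact point.

Away from contact points we can therefore define a continuous branch of $\arg\Xi(z)$ by
continuation in $r$, starting from the value $\pi$ at $r=0$. It lies in $(0,2\pi)$
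wherever $|F|\le|G|$, in particular near the contact points and near $\pm i$. It extends
to the ends of the segment with values in $(0,2\pi)$.

\smallskip
Now go up the arc, using the branch of $\arg\Xi$ in $(-\pi,\pi)$, and down the segment,
using the branch just defined. They agree at $it_*$ and differ by $2\pi$ at $-it_*$.
Without boundary zeros, the total increment would be $2\pi$.

Cut off small neighbourhoods of $\pm i$ and of the finitely many boundary zeros. Around
a zero of order $l$ the true increment is $-l\pi+o(1)$. The chosen branch jumps there by
at most $2\pi$ on the segment, and by at most $\pi$ on the arc. The resulting correction
is a multiple of $2\pi$. So it is at most $0$ on the segment, and at most $-2\pi$ on the
arc, where $l\ge2$. As there is a contact point, the total increment is at most $0$. By
the argument principle, $\Xi$ has no zero in $W$, a contradiction.
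\end{proof}

\subsection{Proof of Theorem \ref{thm-chords} for $1<p\le4$}
We use the Leray--Schauder principle \cite{GD}. It says that a homotopy
$\overline U\times[\kappa_0,1]\to\cA$ with relatively compact range, which ends at the
constant map $0\in U$ and has no fixed point in $\overline U\setminus U$, has a fixed
point for each parameter.

For $p<4$ this gives $F=T_\kappa F$ with $\kappa=\eps/a_\infty$. From
$F(\infty)=(1-\kappa)F(\infty)^*$ we get $F(\infty)=b_\infty$ and
$\kappa G(\infty)=\eps$. For $p=4$, keep $\eps$ fixed and take a limit of these
solutions as $p\uparrow4$. The proof of Lemma \ref{lem:compact} allows this, because
$\gamma=\pi/3$ does not depend on $p$. In both cases $G=F^*$ on $(0,\infty]$, the map
$g$ has the properties in Lemma \ref{lem:inverse}, and
\begin{equation}\label{eq:F}
 F(s)=\frac{\eps\,\omega(s)}{g(s)-s},\qquad \phi(s)=s-\frac{\eps\,\omega(s)}{G(s)} .
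\end{equation}

Being even, $F$ is a holomorphic function of $C$ near $C=1$. By \eqref{eq:s} and
\eqref{eq:F} its graph is invariant. So Lemma \ref{lem:flip} gives $b_k=F(s_k)$ for
large $k$ along each geometric chain. If $b_{k+1}=F(s_{k+1})$ and $s_k\ge0$, then
$s_k=\phi(s_{k+1})$. Hence $s_{k+1}=g(s_k)$ and $b_k=F(s_k)$. Since $g(0)>0$, this
argument also gives $b_0=F(s_0)$ for small $s_0<0$, with $F$ continued across $0$.

Applying this to both ends of a nearly vertical chord through $o_2$, we obtain
\[
 F(s)^p+F(-s)^p=1\qquad\text{near }s=0 .
\]
Let $u_1\le1$ be maximal such that $g(iu)\in H$ for $0\le u<u_1$. The identity continues
along the imaginary axis and gives $\Re F(iu)^p=\frac12$ for $0\le u<u_1$. As $F(0)>0$,
continuity yields $F(iu_1)\in\cS$. But \eqref{eq:F} shows that $\Re F(iu_1)=0$, a
contradiction. \qed

\section{Exponents from five on}
In this section we consider parameters with
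\begin{equation}\label{eq:param}
 p\ge5,\qquad 0<\eps^2\le\varrho^2(h+0.01).
\end{equation}
They form a path-connected set, which contains $\eps^2=1/200$ for every $p\ge5$. We have
$5h\le\pi/2$, $\eps^2<0.246$, $\varrho^2>0.757$, $\cos2h>0.809$ and
$\cos h/\cos2h<1.176$. Let
\[
 \cD=\{z\ne0:|\arg z|\le4h,\ \Re z^p\le\tfrac12\}.
\]
If $z\in\cD$, then $z^*\in\cS$. Apart from $0$, the boundary of $\cD$ consists of
$\partial\cS$ and an outer part $\Gamma$. A point $xe^{-i\psi}\in\Gamma$ with $\psi>0$
is of one of two types:
\[
 \text{(I)}\ \ \psi=3h+\tau,\ 0<\tau\le h,\ x^p\sin p\tau=\tfrac12;\qquad\quad
 \text{(II)}\ \ \psi=4h,\ x\le\varrho .
\]

\subsection{A barrier}
\begin{lemma}\label{lem:barrier}
Suppose that a chain has $b_0\in\cS$, and that $b_k\in\cD$ and $\Re C_k\ge0$ for all
$k\ge1$. Then no $b_n$ lies in $\Gamma$.
\end{lemma}
\begin{proof}
All $a_k$ lie in $\cS$. Dropping the index $k$, we write
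\[
 a=re^{i\alpha},\quad b=xe^{-i\psi},\quad \beta=\alpha+\psi,\quad
 \delta=\alpha+h\in(0,2h),\quad \xi=2\eps C=X+iV .
\]
The quantity we follow is $J=\Im(e^{-ih}\xi)=V\cos h-X\sin h$. Put
\[
 f(x)=x\sin4h-\frac{\eps^2\sin2h}{x},\qquad \lambda=(\cot2h)^{1/p}>1,\qquad
 f_*(x)=f(\max(x,\lambda)).
\]
Note that
\begin{equation}\label{eq:flambda}
 f(\lambda)\ge1.47\sin2h .
\end{equation}
For $p\ge6$ this follows from $\cos2h>0.866$, and for $p\le6$ from $\lambda>1.054$. By
\eqref{eq:C}, the condition $X\ge0$ reads
\begin{equation}\label{eq:X}
 (x^2+\eps^2)\cos\psi\le r^2\cos(\beta+\alpha).
\end{equation}
Since $r^p\sin p\delta\ge\frac12$, concavity of the sine gives
\begin{equation}\label{eq:support}
 r^2\sin(\tau+2\delta)\ge
 r^2\Bigl(\sin\frac{p\tau}{p-2}\Bigr)^{1-2/p}(\sin p\delta)^{2/p}
 \ge\varrho^2(\sin\tau)^{1-2/p}\qquad(0<\tau\le2h).
\end{equation}

\smallskip\noindent\emph{Step 1: if $k\ge1$, $\alpha\le0$ and $\beta\le2h$, then
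$J_{k+1}\le f_*(x_{k+1})$.} Let $m=\max(x_{k+1},\lambda)$, so that $m^p\ge\cot2h$. From
$x_{k+1}^p=|1-a^p|\ge r^p-\sin p\delta$ we get
\[
 r\le m(1+\tan2h\sin\delta).
\]
By \eqref{eq:C},
\[
 J_{k+1}=r\sin(\delta-2h)+\frac{x^2}{r}\sin(2\psi+\delta)-\frac{\eps^2}{r}\sin\delta .
\]
If $2\psi+\delta\le0$, this is negative. If $0<2\psi+\delta<2h$, then $|\psi|<h$, and
\eqref{eq:X} gives $J_{k+1}\le r\sin h\le f(m)$. Otherwise $2h\le2\psi+\delta\le6h$ and
$\beta>0$. Substituting \eqref{eq:X}, we get
\begin{align*}
 J_{k+1}&\le r\Bigl(\sin(2\beta+\delta)-\sin\delta\,
 \frac{\cos(\beta+\alpha)}{\cos(\beta-\alpha)}\Bigr)
 -\frac{\eps^2}{r}\bigl(\sin(2\psi+\delta)+\sin\delta\bigr)\\
 &\le r\sin4h\,(1-\tan2h\sin\delta)-\frac{\eps^2}{r}(\sin2h+\sin\delta)\le f(m).
\end{align*}

\smallskip\noindent\emph{Step 2: let $k\ge1$, $\alpha\le0$ and $\beta>2h$. If
$J_k\le f_*(x)$, then $J_k\le f(\lambda)$ and $J_{k+1}\le f(\lambda)$.} For
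$\psi=3h+\tau$ with $0\le\tau\le h$, and for any $\alpha$, we have
\begin{equation}\label{eq:J}
 J=x\sin(4h+\tau)+\frac{r^2\sin(\tau+2\delta)-\eps^2\sin(2h+\tau)}{x}>f(x),
\end{equation}
because $r\ge\varrho>\eps$. For $2h<\psi\le3h$ and $\theta=4h-\psi$ we have
\[
 \Im(e^{-i\theta}\xi)=x\sin4h+
 \frac{r^2\sin(2\beta-4h)-\eps^2\sin(2\psi-4h)}{x}>f(x).
\]
As $X\ge0$ and $\theta\ge h$, this gives $J>f(x)$ when $x\ge\lambda$. In both cases the
hypothesis forces $x<\lambda$, so $J_k\le f(\lambda)$.

Next, $\xi_{k+1}=(b/a)\xi+2\eps^2/a$, and \eqref{eq:X} gives
$(x/r)^2\cos(\beta+h)\le\cos(\beta-h)$. With $\gamma_0=\sqrt{\cos h\cos3h}<\cos h$, it
follows that
\begin{equation}\label{eq:contract}
 J_{k+1}\le\frac xr\bigl(V\cos(\beta+h)-X\sin(\beta+h)\bigr)
 \le\frac{\gamma_0}{\cos h}\max(J_k,0).
\end{equation}

\smallskip\noindent\emph{Step 3: if $b_k$ is of type {\rm(I)}, then $J_k>f_*(x)$.} By
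\eqref{eq:J} we may assume $y=\lambda/x>1$. Then $y^p\le2p\cot2h\sin\tau$. Since
$y-1\le\frac1p(1-\frac1p)^{p-1}y^p$, we obtain $y-1\le0.82\cot2h\sin\tau$. By
\eqref{eq:support}, $r^2\sin(\tau+2\delta)\ge Kx^2\sin\tau$, where
\[
 K=(\sin p\tau/\sin\tau)^{2/p}\ge h^{-2/p}\ge e^{1.47h}.
\]
Insert these bounds in \eqref{eq:J}, and use $\eps^2/x^2\le h+0.01$. The result is
\begin{align*}
 \frac{J-f(\lambda)}{x\sin\tau}
 &\ge K+\cos4h-\sin4h\tan\frac h2-1.64\cos^22h-1.82(h+0.01)\\
 &\ge0.217-0.35h-0.94h^2>0 .
\end{align*}

\smallskip\noindent\emph{Step 4: if $b_k$ is of type {\rm(II)}, then $V_k>f(\lambda)$
and $V_k>1.8\sin2h$.} Let $c=\varrho^2(\sin2h)^{1-2/p}$. By \eqref{eq:support} with
$\tau=2h$,
\[
 V\ge x\sin4h+\frac{c-\eps^2\sin4h}{x},\qquad\text{so}\qquad
 V^2\ge4\sin^24h\,\Bigl(\frac c{\sin4h}-\eps^2\Bigr).
\]
Here $c/\sin4h\ge0.468/\cos2h$, which gives the second claim. Also
$c/\sin4h\ge\lambda^2\varrho^2(\frac12+h^2)$, and
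$f(\lambda)\le\lambda\sin4h\,(1-\frac e2)$ with $e=\eps^2/\lambda^2<\frac14$. So the
first claim follows from
\[
 \varrho^2(\tfrac12+h^2)-0.77e\ge0.757\,(0.492+h^2-0.77h)>\tfrac14 .
\]

\smallskip\noindent\emph{Step 5: conclusion.} Suppose $b_n\in\Gamma$. After conjugation,
$\psi_n>0$. Let $j<n$ be the last index with $\psi_j\le2h$. For $j\le k<n$ we have
$\Im b_{k+1}^p\ge0$, so $\alpha_k\le0$.

Assume first that $j\ge1$. Step 1 applies at $j$. Steps 1 and 2 then give
\begin{equation}\label{eq:induct}
 J_k\le f_*(x_k)\qquad(j<k\le n).
\end{equation}
By Step 3, $b_n$ is of type (II). Then $\alpha_{n-1}=0$ and $r_{n-1}<1$, and
\eqref{eq:X} gives $x^2\le r^2-\eps^2$ at the index $n-1$. At this index,
\begin{equation}\label{eq:V}
 V_n=\frac{x^2}{r}\sin2\beta=\frac xr\,(V\cos\beta-X\sin\beta).
\end{equation}
If $\beta\le2h$, the first form gives $V_n\le f(1)$. If $\beta>2h$, the second form and
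Step 2 give $V_n\le f(\lambda)$. Both contradict Step 4.

Now assume $j=0$, and let $r=r_0$, $\delta=\delta_0$. From
$b_0^2=a_0^2+\eps^2-a_0\xi_1$, $\Im(e^{2ih}b_0^2)\ge0$ and $X_1\ge0$ we obtain
\begin{equation}\label{eq:first}
 V_1\le\frac{r\sin2\delta+\eps^2r^{-1}\sin2h}{\cos(h+\delta)}
 \le\Bigl(r+\frac{\eps^2}{r}\Bigr)\tan2h,\qquad J_1\le V_1\cos h .
\end{equation}
If $x_1^p\ge3$, then $r\le1.06x_1$ and $\eps^2/x_1^2<0.159$. Hence
$J_1\le1.44x_1\sin2h\le f(x_1)$. So \eqref{eq:induct} holds again, and we conclude as
above, unless $n=1$ and $b_1$ is of type (II), which $x_1>1$ excludes. It remains to
consider $x_1^p<3$, in which case $r^p<4$.

Let $n=1$. For type (II), $r<1$ and $V_1<1.55\sin2h$, contrary to Step 4. For type (I),
$r=x_1$ and $\delta=\tau$. If $r\le1$, then \eqref{eq:first} gives $J_1<1.47\sin2h$. If
$r>1$, then $\delta<h/3$, and it gives $J_1<\sin2h$. Both contradict Step 3 and
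\eqref{eq:flambda}.

Let $n\ge2$. If $\beta_1\le2h$, Step 1 applies at the index $1$, and we conclude as for
$j\ge1$. If $\beta_1>2h$, then \eqref{eq:contract} and \eqref{eq:first} give
\[
 J_2\le\frac{\gamma_0}{\cos2h}\Bigl(r+\frac{\eps^2}r\Bigr)\sin2h\le1.46\sin2h .
\]
Indeed, $\gamma_0\le\cos2h$ always. For $p\ge6$ we have $r+\eps^2/r<1.46$, and for
$p\le6$ we have $r+\eps^2/r<1.51$ and $\gamma_0<0.955\cos2h$. Thus \eqref{eq:induct}
holds from $k=2$ on, and we conclude as before, unless $n=2$ and $b_2$ is of type (II).
In that last case \eqref{eq:V} and \eqref{eq:first} give $V_2\le1.51\sin2h$, contrary to
Step 4.
\end{proof}

\subsection{Continuation in the parameters}
The backward step is
\[
 a_k=b_{k+1}^*,\qquad b_k=\sqrt{a_k^2-2\eps a_kC_{k+1}+\eps^2},\qquad
 C_k=(a_kC_{k+1}-\eps)/b_k .
\]
At $(b_\infty,1)$ it has the eigenvalues $\Lambda=(a_\infty/b_\infty)^2>1$ and
$-(b_\infty/a_\infty)^{p-1}\in(-1,0)$. By Poincar\'e's linearization of the unstable
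curve, there is a unique holomorphic germ $t\mapsto\mathbf x(t)=(b,C)$ through the fixed
point, with $q=t+O(t^2)$, on which the backward step is $t\mapsto\Lambda t$. It is real
for real $t$ and depends continuously on $(p,\eps)$. This includes the limit
$p\to\infty$, in which $b^*$ is replaced by $1$.

A chain is \emph{admissible} if it satisfies the hypotheses of Lemma \ref{lem:barrier}
and $(b_k,C_k)=\mathbf x(\Lambda^{-k}t)$ for some $t$ and all large $k$. The number $t$
is nonzero and determines the chain. The backward step extends all terms to holomorphic
functions of nearby $t$, continuous in $(p,\eps)$. The terms $b_0$ and $C_0$ cannot both
be constant in $t$, since locally they determine all later terms. By \eqref{eq:q},
\begin{equation}\label{eq:mono}
 \Re C_k\ge0\quad\Longrightarrow\quad|q_{k+1}|<|q_k|\le1\ \text{ and }\ \Re C_{k+1}>0 .
\end{equation}

\begin{lemma}\label{lem:bounded}
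Over any compact set of parameters, the triples $(p,\eps,t)$ of admissible chains form a
compact set. For fixed $\eps$, the bounds on $|a_k|$ and $|t|$ are uniform in $p$.
\end{lemma}
\begin{proof}
Let $R=\sup_k|a_k|$. For $k\ge1$ we have $|\arg(a_k+b_k)|\le4h$ and $|b_k|\le2R$. So
\eqref{eq:q} gives
\[
 |q_{k+1}|\le(1-c/R)|q_k|,\qquad |q_k-q_{k+1}|\le\frac{|q_k|-|q_{k+1}|}{\cos4h},
\]
where $c>0$ depends only on a lower bound for $\eps$. The second inequality implies
$|1+q_k|\le5|1+q_j|$ for $j\ge k$. As $1-C^2=4q/(1+q)^2$, \eqref{eq:q} yields
\[
 \prod_{l=k}^{j-1}\Bigl|\frac{b_l}{a_l}\Bigr|\le5\Bigl|\frac{q_j}{q_k}\Bigr|^{1/2}.
\]
Iterating $|a_{k-1}|^p\le1+|b_k/a_k|^p|a_k|^p$, we get $R^p\le5^pR/c$. So $R$ is bounded
and $q_k\to0$ at a uniform geometric rate. Since $q\asymp t$ on the local curve, the
chain enters a fixed piece of it in boundedly many steps. Hence $t$ is bounded.

The condition $\Re C_1\ge0$ bounds $b_0$, by \eqref{eq:C} and
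$|\arg(b_0^2/a_0)|\le3h$. Thus all $C_k$ are bounded. Finally, $|a_k|\ge\varrho>\eps$ and
\eqref{eq:chain} keep $b_k$ away from $0$. So limits of admissible chains are admissible.
\end{proof}

Call an admissible chain \emph{extreme} if $\Re C_0\ge0$. If an admissible chain has
$b_k\in\partial\cS$ for some $k\ge1$, then its tail from $k$ on is extreme.

\begin{proposition}\label{prop:extreme}
For parameters satisfying \eqref{eq:param}, there is no extreme chain.
\end{proposition}
\begin{proof}
Call a parameter \emph{regular} if it has no extreme chain. This is an open condition by
Lemma \ref{lem:bounded}. Two admissible chains, with numbers $t$ and $\tilde t$, are
\emph{matched} if $(t,\tilde t)$ is a zero of
\[
 \Phi(t,\tilde t)=(b_0-\tilde a_0,\ \tilde b_0-a_0).
\]
Then $\tilde C_1=-C_0$ and $C_1=-\tilde C_0$ by \eqref{eq:C}.

At a regular parameter, a matched pair has $\Re C_k>0$ and $b_k\in\intt\cD$ for $k\ge1$,
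and likewise for the second chain. This follows from Lemma \ref{lem:barrier} and
\eqref{eq:mono}. Hence all nearby zeros of $\Phi$ are matched pairs. The matched pairs
thus form a compact analytic subset of an open set in $\C^2$, which is finite. Their
number $\mathcal N$, counted with multiplicity, is locally constant among regular
parameters.

\smallskip\noindent\emph{Step 1: for $\eps^2=1/200$ and large $p$, the parameter is
regular and $\mathcal N\le1$.} By \eqref{eq:X} and Lemma \ref{lem:bounded}, there is
$\theta<1$ such that $|b_k|\le\theta|a_k|$ whenever $\Re C_k\ge0$ and $p$ is large. Then
$|a_k|^p\le1/(1-\theta^p)$, so these $b_k^p$ tend to $0$ uniformly as $p\to\infty$. In
particular there is no extreme chain, and all $a_k$ tend to $1$.

For matched pairs, $b_0=\tilde a_0\to1$ and $C_1\to\eps/2$. So both chains tend to the
unique real chain with $a_k=1$, $b_k>0$ and $C_1=\eps/2$. Near it, $\Phi$ tends to
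$(b_0(t)-1,\,b_0(\tilde t)-1)$, where $b_0^2=1+\eps^2-2\eps C_1(t)$. When $a_k=1$, the
value $C_1$ determines $t$ holomorphically, so $C_1'(t)\ne0$. The limiting zero is
therefore simple.

\smallskip
Suppose the proposition fails. Follow a path from a parameter of Step 1 up to the first
irregular parameter $P_*$. Before $P_*$ we have $\mathcal N\le1$.

\smallskip\noindent\emph{Step 2: at $P_*$, every extreme chain has $\Re C_0=0$ and
$b_0\in\partial\cS$.} Take an extreme chain with the least $|q_0|$. By minimality,
\eqref{eq:mono} and Lemma \ref{lem:barrier}, its conditions for $k\ge1$ hold strictly, so
they persist under perturbation. Suppose $|q_0|<1$. If $b_0$ is not constant in $t$, we
can move $b_0$ into $\intt\cS$, and this gives extreme chains before $P_*$. If $b_0$ is
constant, we can decrease $|q_0|$. Both are impossible, so all extreme chains have
$\Re C_0=0$.

Now take an extreme chain with the largest $\Re b_0^p$, and suppose this exceeds
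$\frac12$. If $C_0$ is not constant, we can make $\Re C_0>0$. If it is constant, we can
increase $\Re b_0^p$. Again both are impossible.

\smallskip\noindent\emph{Step 3: near a matched pair at $P_*$, every zero of $\Phi$, at
$P_*$ or shortly before, is a matched pair, possibly after replacing $(t,\tilde t)$ by
$(\Lambda^{\pm1}t,\Lambda^{\mp1}\tilde t)$.} If $\Re C_0<0<\Re C_1$, all conditions are
strict by Step 2. By symmetry it remains to treat $\Re C_0=0$. Then only the conditions
on $b_0$, $\tilde b_1$ and $\tilde C_1=-C_0$ are not strict. At a nearby zero,
$b_0^p+\tilde b_1^p=1$.

If this zero has $\Re C_0\le0$, then $\Re\tilde b_1^p\le\frac12$, by Step 2 or by
regularity. So the pair is matched. If it has $\Re C_0>0$, then $\Re b_0^p<\frac12$ for
the same reason. In this case put $(a_{-1},b_{-1})=(\tilde b_1,\tilde a_1)$ in front of
the first chain, and delete the initial term of the second. The new pair is matched.

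\smallskip\noindent\emph{Step 4: matched pairs at $P_*$ are isolated zeros of $\Phi$.} No
matched pair has $t<0$. Such a chain would be real with $C_1>1$, and then
$C_0=(a_0C_1-\eps)/b_0>0$, whereas $\Re C_0=-\Re\tilde C_1\le0$. So $\arg t$ is
continuous on the compact set of non-isolated matched pairs. If this set is nonempty,
take a point where $\arg t$ is largest. A complex curve of zeros passes through it. On
this curve $t$ is not constant, because $t$ determines $\tilde t$ locally. By Step 3 and
the open mapping theorem, a larger value of $\arg t$ occurs, a contradiction.

\smallskip\noindent\emph{Step 5: conclusion.} Take an extreme chain at $P_*$. By Step 2,
$b_0^*=\bar b_0$ and $-C_0=\bar C_0$. So it is matched with the chain that starts at
$(b_0,a_0)$ and continues with $(\bar a_k,\bar b_k)$, $k\ge0$. This zero of $\Phi$ is
isolated, so it persists shortly before $P_*$, by Rouch\'e's theorem in $\C^2$. By Step 3
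we obtain matched pairs, at regular parameters, with $\Re C_0$ or $\Re C_1$ arbitrarily
close to $0$.

On the other hand, $\mathcal N\le1$. So a matched pair is invariant under conjugation and
under the exchange of its two chains. Hence $a_0=b_0\in(0,1)$, and
$C_1=-C_0=\eps/(2a_0)>\eps/2$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-chords} for $p\ge5$}
One end $P_0$ of the vertical chord through $o_2$ has $b_0\ge\varrho$. Its geometric
chain has $C_0=0$ and $1>a_0^2\ge\varrho^2+\eps^2$. Thus
\[
 \eps^2<\varrho^2(4^{1/p}-1)\le\varrho^2(h+0.01),
\]
and \eqref{eq:param} holds. By Lemma \ref{lem:flip}, the chain eventually lies on the
curve $\mathbf x$. Since $b_k\to b_\infty<\varrho$, there is a last index $k$ with
$b_k\ge\varrho$, and $C_k\ge0$ there. The tail from this index on is extreme, contrary to
Proposition \ref{prop:extreme}. \qed

\section{Proof of Theorem \ref{thm-sections}}
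Let $o$ be a $k$-equisectional point of $K$, and let $E$ be a $k$-dimensional subspace.
The section $K\cap(o+E)$ has volume
\[
 \frac1{2k}\int_{S^{n-1}\cap E}\bigl(\rho_o(u)^k+\rho_o(-u)^k\bigr)\,du .
\]
By Funk's theorem, an even continuous function on $S^{n-1}$ is determined by its
integrals over the spheres $S^{n-1}\cap E$ (see \cite[Section 7.2]{Ga}). So the integrand
is constant, that is, $o$ is $k$-equichordal. If $K$ had two such points, so would its
intersection with a two-dimensional plane containing them. Every integer $k\ge2$ lies in
$(1,4]\cup[5,\infty)$, so this contradicts Theorem \ref{thm-chords}. \qed

\end{document}
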